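\documentclass[a4paper,10pt]{scrartcl}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumptions}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\diag}{diag}

\title{Extreme eigenvalues and disk counting statistics in the single ring theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the eigenvalues of $UTV$, where $U,V$ are independent Haar unitary $n\times n$ matrices and $T$ is deterministic. For bounded $T$ with a non-degenerate limiting singular value distribution, we prove that the spectral radius and the rightmost eigenvalue have Gumbel fluctuations. They behave as for a Ginibre matrix whose effective size is determined by two moments of $T^2$. We also show that the number of eigenvalues in a disk satisfies a central limit theorem and the Jancovici--Lebowitz--Manificat law, with exact constants, for all deviations of order $o(n)$. Finally, we prove the single ring theorem assuming only that the singular value distribution converges weakly. The proofs extend the Bernoulli sum method of Fenzl and Lambert to a setting where the radii are not independent.
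\end{abstract}

\section{Introduction and results}

\subsection{Introduction}\label{sec:intro}

Many non-Hermitian random matrices have a law which is unchanged by unitary multiplication on either side. Examples are the Ginibre ensemble, truncations and sums of Haar unitary matrices, and the models of Feinberg and Zee \cite{FZ}. Conditionally on its singular values, such a matrix has the form
\[
A=UTV,\qquad T=\diag(\sqrt{a_1},\dots,\sqrt{a_n}),\quad a_i\ge0,
\]
where $U,V$ are independent and Haar distributed on $\mathrm U(n)$. The \emph{single ring theorem} of Guionnet, Krishnapur and Zeitouni \cite{GKZ} says that the eigenvalues $\lambda_1,\dots,\lambda_n$ of $A$ fill a single annulus, according to a law computed by Haagerup and Larsen \cite{HL}. Much less is known about fluctuations. To our knowledge, neither the order nor the limit law of the fluctuations of the spectral radius has been determined outside exactly solvable cases. Our first aim is to settle this problem.

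For the Ginibre ensemble, the answer follows from a classical identity.

\begin{theorem}[\cite{K}]\label{thm:kostlan}
For an $n\times n$ matrix with i.i.d.\ standard complex Gaussian entries, the squared moduli of the eigenvalues are distributed, as a set, like independent gamma variables of shapes $1,\dots,n$.
\end{theorem}

Fenzl and Lambert \cite{FL} turned this identity into a general method for rotation-invariant determinantal processes. The number of points in a disk is a sum of independent Bernoulli variables. Their parameters pass from $1$ to $0$ along a smooth profile, and the fluctuations and deviations of the count can be read off from that profile.

For general $T$, the eigenvalues of $A$ are not determinantal and their moduli are not independent. We show that the method still works once probabilities are replaced by conditional probabilities in a suitable filtration. Let
\[
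\mu_n=\frac1n\sum_{i=1}^n\delta_{a_i},\qquad m=\frac1n\sum_{i=1}^n a_i,\qquad \sigma^2=\frac1n\sum_{i=1}^n(a_i-m)^2,\qquad N=\frac{nm^2}{\sigma^2}.
\]

\begin{theorem}\label{thm:gumbel}
Suppose that $\|T\|$ is bounded and that $\mu_n$ converges weakly to a measure $\mu$ which is not a point mass. Let
\[
\gamma=\log\frac N{2\pi}-2\log\log N,\qquad \gamma'=\frac{\log N-5\log\log N-\log(2\pi^4)}2 .
\]
Then each of the random variables
\[
\sqrt{4N\gamma}\,\Bigl(\frac{\max_i|\lambda_i|}{\sqrt m}-1-\sqrt{\frac{\gamma}{4N}}\Bigr),\qquad
\sqrt{4N\gamma'}\,\Bigl(\frac{\max_i\operatorname{Re}\lambda_i}{\sqrt m}-1-\sqrt{\frac{\gamma'}{4N}}\Bigr)
\]
converges in law to a Gumbel variable $\mathcal G$, where $\P[\mathcal G\le x]=\exp(-e^{-x})$.
\end{theorem}

These are the formulae for a Ginibre matrix of size $N$. No assumption is made on the small singular values, on the regularity of $\mu$, or on the speed at which $\mu_n$ converges.

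Inside the ring, let $F_n(r)$ be the mass which the Haagerup--Larsen law associated with $\mu_n$ gives to the disk of radius $r$. Its definition, and those of the radii $r_\pm$ of the ring, are recalled in Section~\ref{sec:background}. Set
\[
\Xi_r=\#\{i:|\lambda_i|\le r\}-nF_n(r),\qquad N_r=\tfrac n2\,rF_n'(r).
\]

\begin{proposition}\label{prop:jlm}
Under the hypotheses of Theorem~\ref{thm:gumbel}, fix $r\in(r_-,r_+)$. Then $(\pi/N_r)^{1/4}\,\Xi_r$ converges to a standard Gaussian, in law and with all moments. If $n^{1/4}\ll\Delta\ll n$, then for either sign
\[
-\log\P[\pm\Xi_r\ge\Delta]\sim
\begin{cases}
\sqrt\pi\,\Delta^2/(2\sqrt{N_r}), & \Delta\ll\sqrt n,\\
\sqrt{N_r}\,I(s), & \Delta/\sqrt{N_r}\to s\in(0,\infty),\\
\Delta^3/(6N_r), & \Delta\gg\sqrt n,
\end{cases}
\]
where $I$ is the convex conjugate of the function $\Lambda$ in \eqref{eq:Lambda}.
\end{proposition}

This is the law predicted for Coulomb gases by Jancovici, Lebowitz and Manificat \cite{JLM}, with the constants obtained for the Ginibre process in \cite{FL}.

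We now compare these statements with earlier work. Guionnet and Zeitouni \cite{GZ} proved that the extreme moduli converge to the radii of the ring. The best estimate we know for the spectral radius is due to Benaych-Georges \cite{BG}, who bounds its excess over $\sqrt m$ by $O(n^{-1/6}\log n)$. Theorem~\ref{thm:gumbel} shows that the true order is $\sqrt{\log n/n}$ and identifies the fluctuations. Gumbel limits were known for the Ginibre ensemble \cite{R,B,CESX}, for related determinantal models \cite{CP,JQ}, and for matrices with i.i.d.\ complex entries \cite{CEX}. The mean density of eigenvalues of $A$ was computed in \cite{WF}. Inside the ring, Bao, Erd\H os and Schnelli \cite{BES} proved the optimal local law, which concerns smooth test functions and does not give the fluctuations of $\Xi_r$. For disk counts in other models, see \cite{ABE,BL,NSV}.

The technical hypotheses of \cite{GKZ} were weakened or removed in \cite{RV,BD,BES,HZ}. These works assume that $T$ is bounded. Theorem~\ref{thm:ring} below removes this assumption as well.

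\begin{remark}
If $\|T^{-1}\|$ is also bounded, Theorem~\ref{thm:gumbel} applied to $A^{-1}$ gives a Gumbel law for the inner radius. Our arguments do not cover Haar orthogonal matrices. Unlike \cite{FL}, we obtain the deviation probabilities only on the logarithmic scale.
\end{remark}

\subsection{Background and notation}\label{sec:background}

\paragraph{Notation.}
We write $\varphi$ for the standard Gaussian density and $\Phi(y)=\int_y^\infty\varphi$ for its tail. The constants $c,C>0$, and those implicit in $O(\cdot)$, may change from line to line but do not depend on $n$. We always take $n$ large. We put $M=T^2$ and $\ip vw=v^*w$. A starred sum runs over tuples of distinct indices in $\{1,\dots,n\}$.

\paragraph{The Haagerup--Larsen law.}
Let $\mu$ be a probability measure on $[0,\infty)$ and $x_\mu=1-\mu(\{0\})$. If $x_\mu>0$, then
\[
h(u)=\int\frac{ua}{1+ua}\,d\mu(a)
\]
is an increasing bijection from $(0,\infty)$ to $(0,x_\mu)$. For $x=h(u)$, define
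\begin{equation}\label{eq:q}
q(x)=\frac{x}{u(1-x)}=\frac{\int a(1+ua)^{-1}d\mu(a)}{\int(1+ua)^{-1}d\mu(a)},
\end{equation}
and let $q=0$ on $[x_\mu,1)$. The Haagerup--Larsen law $\nu_\mu$ is the law of $\sqrt{q(x)}\,e^{i\theta}$, where $x\in(0,1)$ and $\theta\in(0,2\pi)$ are independent and uniform \cite{HL,HS}.

The derivative of \eqref{eq:q} in $u$ is minus the covariance of $a$ and $a/(1+ua)$ under the probability measure proportional to $(1+ua)^{-1}d\mu$. So if $\mu$ is not a point mass, then $q'<0$ on $(0,x_\mu)$. There $q$ decreases from $r_+^2=\int a\,d\mu$ to $r_-^2=(\int a^{-1}d\mu)^{-1}$.

We write $h_n,q_n$ for the functions associated with $\mu_n$, and set $N(x)=-nq_n(x)/q_n'(x)$. Then $q_n(0)=m$ and $N(0)=N$. If $q_n(x_r)=r^2$, then $F_n(r)=1-x_r$ and $N_r=N(x_r)$.

\paragraph{The limiting cumulant generating function.}
As in \cite{FL}, for $z\in\R$ let
\begin{equation}\label{eq:Lambda}
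\Lambda(z)=\int_\R\bigl(g_z(s)-z\Phi(s)\bigr)\,ds,\qquad g_z(s)=\log\bigl(1+\Phi(s)(e^z-1)\bigr).
\end{equation}
The function $\Lambda$ is smooth, even and strictly convex, and
\begin{equation}\label{eq:Lasym}
\Lambda(z)\sim\frac{z^2}{2\sqrt\pi}\quad(z\to0),\qquad \Lambda(z)\sim\frac{2\sqrt2}3|z|^{3/2}\quad(|z|\to\infty).
\end{equation}
The first relation is $\int\Phi(1-\Phi)=\pi^{-1/2}$. The second follows by dominated convergence from $g_z(t\sqrt z)/z\to(1-t_+^2/2)_+$ as $z\to+\infty$.

\paragraph{Quadratic forms on the sphere.}
Let $v$ be uniform on the unit sphere of $\C^d$, and let $B$ be Hermitian with eigenvalues $b_i$. Then $\ip v{Bv}$ has the law of $\sum b_iE_i/\sum E_i$, where the $E_i$ are i.i.d.\ standard exponential variables. Concentration on the sphere \cite{V} gives
\begin{equation}\label{eq:conc}
\P\bigl[|\ip v{Bv}-d^{-1}\tr B|>t\bigr]\le2\exp(-cdt^2/\|B\|^2),\qquad t>0.
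\end{equation}
We also need Cram\'er's theorem in the following form.

\begin{lemma}\label{lem:cramer}
There is $c_0>0$ such that, if $\sum\alpha_i^2=1$, $\max|\alpha_i|\le\varepsilon\le c_0$ and $|y|\le c_0/\varepsilon$, then
\[
\P\Bigl[\sum\alpha_i(E_i-1)>y\Bigr]=\Phi\bigl(y+O(\varepsilon(1+y^2))\bigr).
\]
\end{lemma}
\begin{proof}
The sum is centred with variance $1$, and its $p$-th cumulant is at most $(p-1)!\,\varepsilon^{p-2}$ in modulus for $p\ge3$. Under this cumulant bound, \cite[Lemma 2.3]{SS} shows that the probability equals $\Phi(y)\exp(O(\varepsilon(1+y)^3))$ for $0\le y\le c_0/\varepsilon$. Since $-(\log\Phi)'(s)\asymp2+s$ for $s\ge-1$, the claim follows for $y\ge0$. For $y<0$, change the signs of the $\alpha_i$.
\end{proof}

\subsection{Main results}\label{sec:main}

Let $v_1,\dots,v_n$ be the columns of $V$ and $\F_k=\sigma(v_1,\dots,v_k)$. Define
\[
\Gamma_k=\dist\bigl(Tv_k,\spn(Tv_1,\dots,Tv_{k-1})\bigr)^2 .
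\]
These are the squared diagonal entries in the QR decomposition of $A$. For $f\colon\C\to\R$ and $l\in\mathbb Z$, write $\hat f_l(t)=\int_0^{2\pi}f(\sqrt t\,e^{i\theta})e^{il\theta}\frac{d\theta}{2\pi}$.

\begin{lemma}\label{lem:kostlan}
For every $T$, the multisets $\{|\lambda_i|^2\}$ and $\{\Gamma_k\}$ have the same law. Moreover, for every bounded Borel function $f\colon\C\to\R$ and every $p\le n$,
\begin{equation}\label{eq:factorial}
\biggl|\,\E{\sum_{i_1,\dots,i_p}}^{\!\!\!*}\ \prod_{j=1}^pf(\lambda_{i_j})-{\sum_{k_1,\dots,k_p}}^{\!\!\!*}\ \E\prod_{j=1}^p\hat f_0(\Gamma_{k_j})\biggr|
\le\sum_{\pi\ne\mathrm{id}}\ {\sum_{k_1,\dots,k_p}}^{\!\!\!*}\ \E\prod_{j=1}^p\bigl|\hat f_{k_j-k_{\pi(j)}}(\Gamma_{k_j})\bigr|,
\end{equation}
where $\pi$ runs over the permutations of $\{1,\dots,p\}$.
\end{lemma}

The first assertion extends Theorem~\ref{thm:kostlan}, and we do not claim it as new. It is essentially contained in the works of Kieburg and K\"osters \cite{KK} and Reddy \cite{Re}, and is related to an earlier identity of Dedieu and Shub \cite{DS}. We prove the whole lemma in Appendix~\ref{sec:app}.

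Let $P_k$ be the orthogonal projection onto $\spn(Tv_1,\dots,Tv_k)$ and $S_k=T(1-P_k)T$. Then $S_0=M$, and $S_k$ is supported on $H_k=\{v_1,\dots,v_k\}^\perp$. Given $\F_k$, the vector $v=v_{k+1}$ is uniform on the unit sphere of $H_k$, and
\begin{equation}\label{eq:step}
\Gamma_{k+1}=\ip v{S_kv},\qquad S_{k+1}=S_k-\frac{S_kvv^*S_k}{\ip v{S_kv}}\quad\text{if }\Gamma_{k+1}>0 .
\end{equation}
The matrices $S_k$ decrease with $k$. Since the columns of $V$ are exchangeable,
\begin{equation}\label{eq:mono}
\Gamma_k\le\ip{v_k}{S_jv_k}\overset{\mathrm d}{=}\Gamma_{j+1}\qquad\text{for }j<k .
\end{equation}
Together with Lemma~\ref{lem:kostlan} and \eqref{eq:conc}, this already gives, for every $T$ and $t>m$,
\begin{equation}\label{eq:tail}
\P[\Gamma_1>t]\le\P\bigl[\max_i|\lambda_i|^2>t\bigr]\le n\,\P[\Gamma_1>t]\le2n\,e^{-cn(t-m)^2/\|T\|^4}.
\end{equation}

\begin{assumption}\label{ass}
The norm $\|T\|$ is bounded in $n$, and $\mu_n\to\mu$ weakly, where $\mu$ is not a point mass.
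\end{assumption}

Under these assumptions, $q_n\to q$ in $C^2[0,x^*]$ for every $x^*<x_\mu$. Hence $q_n\asymp1$, $-q_n'\asymp1$ and $N(x)\asymp n$ on this interval. The next theorem takes the place of the profile assumption of \cite{FL}.

\begin{theorem}\label{thm:profile}
Under Assumptions~\ref{ass}, fix $x^*<x_\mu$. There are $\eta>0$ and $\F_k$-measurable variables $X_k\ge1$, for $0\le k\le x^*n$, with the following properties, where $x=k/n$.
\begin{enumerate}
\item[(i)] $\P[X_k>t]\le Ce^{-ct^2}$ for all $t>0$, and $\frac{\tr S_k}{n-k}=q_n(x)+O(X_k/n)$.
\item[(ii)] If $X_k\le\eta n$ and $|y|\le\eta\sqrt n$, then
\[
\P\Bigl[\Gamma_{k+1}>q_n(x)\Bigl(1+\frac y{\sqrt{N(x)}}\Bigr)\Bigm|\F_k\Bigr]=\Phi\Bigl(y+O\Bigl(\frac{X_k+y^2}{\sqrt n}\Bigr)\Bigr).
\]
\end{enumerate}
\end{theorem}

At the edge, it yields a Poisson limit for sets of arbitrary shape.

\begin{theorem}\label{thm:poisson}
Under Assumptions~\ref{ass}, let $y_n\to\infty$ and let $\Omega_n\subseteq\{w\in\C:\sqrt N(|w|^2-1)\ge y_n\}$ be Borel sets such that
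\begin{equation}\label{eq:beta}
\frac N\pi\int_{\Omega_n}\Phi\bigl(\sqrt N(|w|^2-1)\bigr)\,d^2w\to\beta\in[0,\infty).
\end{equation}
Then the number of eigenvalues of $A/\sqrt m$ in $\Omega_n$ converges in law to a Poisson variable of mean $\beta$.
\end{theorem}

In the bulk, one estimate covers all the regimes of Proposition~\ref{prop:jlm}.

\begin{theorem}\label{thm:mgf}
Under Assumptions~\ref{ass}, fix $r\in(r_-,r_+)$. For every real sequence $z=z_n$ with $|z|\ge n^{-1/3}$ and $z=o(n)$,
\[
\log\E e^{z\Xi_r}=(1+o(1))\sqrt{N_r}\,\Lambda(z).
\]
\end{theorem}

The last result does not require Assumptions~\ref{ass}.

\begin{theorem}\label{thm:ring}
If $\mu_n$ converges weakly to a probability measure $\mu$ on $[0,\infty)$, then $\frac1n\sum_i\delta_{\lambda_i}\to\nu_\mu$ weakly in probability.
\end{theorem}

\section{Applications}\label{sec:applications}

\subsection{Random singular values}

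Suppose now that $A$ is any random matrix whose law is invariant under left and right unitary multiplication. Then $\mu_n$, $m$ and $N$ are random.

\begin{proposition}\label{prop:random}
Assume that $\P[\|A\|\le C]\to1$ for some $C$, and that $\mu_n$ converges weakly in probability to a deterministic measure which is not a point mass. Then the conclusions of Theorem~\ref{thm:gumbel} hold. They remain true with deterministic $\bar m,\bar N$ in place of $m,N$, provided that $\sqrt{n\log n}\,(m-\bar m)$ and $(N/\bar N-1)\log n$ tend to $0$ in probability.
\end{proposition}

The first statement applies to the Feinberg--Zee ensembles with polynomial potential studied in \cite{GKZ}. The condition on $m-\bar m$ cannot be dropped. If the $a_i$ are i.i.d.\ and bounded, then $m$ has Gaussian fluctuations of order $n^{-1/2}$, and these dominate the Gumbel term.

\subsection{Sums of Haar unitary matrices}

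The limiting spectral distribution of a sum of independent Haar unitary matrices was established in \cite{BD}. We obtain its edge fluctuations.

\begin{proposition}\label{prop:sum}
Let $d\ge2$ be fixed and $A=U_1+\dots+U_d$, with independent Haar unitary summands. The conclusions of Theorem~\ref{thm:gumbel} hold with $d$ in place of $m$ and $nd/(d-1)$ in place of $N$.
\end{proposition}

\subsection{Summary and conclusions}

The table lists the limiting parameters of three models. The first two are determinantal, and for them our formulae reduce to the known ones.
\begin{center}
\begin{tabular}{l|c|c|c}
 & $q(x)$ & $m$ & $N/n$\\ \hline
Ginibre ensemble & $1-x$ & $1$ & $1$\\
$T$ a projection of rank $\alpha n$ & $(\alpha-x)_+/(1-x)$ & $\alpha$ & $\alpha/(1-\alpha)$\\
Sum of $d$ Haar unitary matrices & $d^2(1-x)/(d-x)$ & $d$ & $d/(d-1)$
\end{tabular}
\end{center}
For deterministic $T$, the radii near $\sqrt{q_n(x)}$ behave like the Ginibre radii of shape close to $N(x)$. The same function $q_n$ thus fixes both the limiting density and the size of the fluctuations.

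\section{Proofs of main results}

\subsection{Proof of Theorem~\ref{thm:profile}}

We first control a single step of \eqref{eq:step}.

\begin{lemma}\label{lem:ratio}
Let $B\ge0$ act on $\C^d$, with $\|B\|\le C$ and $\tr B\ge cd$. For $v$ uniform on the unit sphere, put
\[
\epsilon(B,v)=\frac{\ip v{B^2v}}{\ip v{Bv}}-\frac{\tr B^2}{\tr B}.
\]
Then $|\E\epsilon|\le C'/d$ and $\P[|\epsilon|>t]\le C'e^{-c'dt^2}$, where $c',C'$ depend only on $c,C$.
\end{lemma}
\begin{proof}
Let $b=\tr B/d$, $\xi_1=\ip v{Bv}-b$ and $\xi_2=\ip v{B^2v}-\frac{\tr B^2}{\tr B}\ip v{Bv}$. Both $\xi_1$ and $\xi_2$ are centred and obey \eqref{eq:conc}, and $\epsilon=\xi_2/(b+\xi_1)$. If $|\xi_1|\le b/2$, then $|\epsilon|\le2|\xi_2|/b$. Otherwise $|\epsilon|\le\|B\|\le2\|B\||\xi_1|/b$. This gives the tail bound. Finally, $b\epsilon=\xi_2-\xi_1\epsilon$, so $b|\E\epsilon|=|\E\xi_1\epsilon|=O(1/d)$ by the Cauchy--Schwarz inequality.
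\end{proof}

Fix $x^{**}\in(x^*,x_\mu)$. For some $\delta>0$, at least $(x^{**}+\delta)n$ of the $a_i$ exceed $\delta$. The matrix $M-S_j$ has rank at most $j$. So for $j\le x^{**}n$, the matrix $S_j$ has at least $\delta n$ eigenvalues above $\delta$. Lemma~\ref{lem:ratio} therefore applies on $H_j$, conditionally on $\F_j$, to $B_j=S_j(1+u_jS_j)^{-1}$ for any bounded deterministic numbers $u_j\ge0$.

Write $\epsilon_j=\epsilon(B_j,v_{j+1})$. These variables have conditional mean $O(1/n)$ and are conditionally sub-Gaussian with variance $O(1/n)$. The exponential maximal inequality for martingales gives
\begin{equation}\label{eq:azuma}
\P\Bigl[\max_{l\le x^{**}n}\Bigl|\sum_{j<l}\epsilon_j\Bigr|>t\Bigr]\le Ce^{-ct^2}.
\end{equation}

The next proposition is the main estimate. Its first-order version is known in the study of Lyapunov exponents \cite{N} and of random projections \cite{DLLM}. To reach an error of order one, we follow a resolvent along characteristics, as is done for Dyson Brownian motion \cite{HuL}.

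\begin{proposition}\label{prop:trace}
For $k\le x^{**}n$, let $x=k/n$ and $\tau_k=n(1-x)q_n(x)$. Then $\P[|\tr S_k-\tau_k|>t]\le Ce^{-ct^2}$.
\end{proposition}
\begin{proof}
The case $k=0$ is trivial. For $k\ge1$, write $\tau=\tau_k\asymp n$ and choose $u_j=(k-j)/\tau$ for $0\le j\le k$. Let $\Psi_j=\tr B_j$. By \eqref{eq:q}, we have $h_n(u_0)=x$ and $\Psi_0=k/u_0=\tau$. Also $\Psi_k=\tr S_k$.

Put $v=v_{j+1}$ and $B_j'=S_{j+1}(1+u_jS_{j+1})^{-1}$. The Sherman--Morrison formula and \eqref{eq:step} give
\[
B_j'=B_j-\frac{B_jvv^*B_j}{\ip v{B_jv}} .
\]
Hence $\tr B_j'=\Psi_j-\tr B_j^2/\Psi_j-\epsilon_j$ and $\tr(B_j')^2=\tr B_j^2+O(1)$.

As a function of $u\ge0$, the trace of $B=S_{j+1}(1+uS_{j+1})^{-1}$ has first derivative $-\tr B^2$ and second derivative $O(n)$. Since $u_{j+1}=u_j-1/\tau$, we get $\Psi_{j+1}=\tr B_j'+\tr B_j^2/\tau+O(1/n)$. Therefore
\[
\Psi_{j+1}-\Psi_j=\frac{\tr B_j^2}{\tau\Psi_j}\,(\Psi_j-\tau)-\epsilon_j+O(1/n).
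\]
The coefficient of $\Psi_j-\tau$ lies between $0$ and $\|M\|/\tau=O(1/n)$. By the discrete Gronwall inequality,
\[
|\Psi_k-\tau|\le C\Bigl(1+\max_{l\le k}\Bigl|\sum_{j<l}\epsilon_j\Bigr|\Bigr),
\]
and \eqref{eq:azuma} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Let $d=n-k$, and let $m_k$ and $\sigma_k^2$ be the mean and variance of the $d$ eigenvalues of $S_k$ on $H_k$. Define
\[
\bar\sigma_k^2=-(1-x)q_n(x)q_n'(x)=\frac{d\,q_n(x)^2}{N(x)},\qquad X_k=1+|\tr S_k-\tau_k|+n(\sigma_k^2-\bar\sigma_k^2)^2 .
\]

(i) The estimate on $\tr S_k$ holds by definition. For the tail bound, let $1\le t\le cn$ with $c$ small, and put $\ell=\lceil\sqrt{nt}\rceil$, so that $k+\ell\le x^{**}n$. By \eqref{eq:step},
\[
\tr S_k-\tr S_{k+\ell}=\sum_{j=k}^{k+\ell-1}\Bigl(\frac{\tr S_j^2}{\tr S_j}+\epsilon(S_j,v_{j+1})\Bigr).
\]
The ratio $\tr S_j^2/\tr S_j$ changes by $O(1/n)$ at each step. Apply Proposition~\ref{prop:trace} at $k$ and $k+\ell$, and \eqref{eq:azuma} with $u_j=0$. With probability at least $1-Ce^{-ct^2}$, we have $|\tr S_k-\tau_k|\le t$ and
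\[
\frac{\tr S_k^2}{\tr S_k}=\frac{\tau_k-\tau_{k+\ell}}\ell+O\Bigl(\frac t\ell+\frac\ell n\Bigr)=q_n(x)-(1-x)q_n'(x)+O\bigl(\sqrt{t/n}\bigr).
\]
Since $\sigma_k^2=m_k\tr S_k^2/\tr S_k-m_k^2$, this yields $\sigma_k^2=\bar\sigma_k^2+O(\sqrt{t/n})$, and so $X_k\le Ct$. As $X_k\le Cn$ always, the tail bound extends to all $t$ after changing the constants.

(ii) Let $t=q_n(x)(1+y/\sqrt{N(x)})$ and $s=t-m_k$. Denote by $b_i$ the eigenvalues of $S_k$ on $H_k$. The conditional probability equals
\[
\P\Bigl[\sum(b_i-t)E_i>0\Bigr]=\P\Bigl[\sum\alpha_i(E_i-1)>y^*\Bigr],\qquad
\alpha_i=\frac{b_i-t}{\sqrt{d(\sigma_k^2+s^2)}},\quad y^*=\frac{s\sqrt d}{\sqrt{\sigma_k^2+s^2}} .
\]
Here $\sum\alpha_i^2=1$. For small $\eta$ we have $\sigma_k\ge c$, so $\max|\alpha_i|\le C/\sqrt n$. Moreover
\[
s\sqrt d/\bar\sigma_k=y+O(X_k/\sqrt n),\qquad \sigma_k=\bar\sigma_k+O(\sqrt{X_k/n}).
\]
Using $X_k\le n$ and $|y|\sqrt{X_k}\le X_k+y^2$, we obtain $y^*=y+O((X_k+y^2)/\sqrt n)$. We also have $|y^*|\le C\eta\sqrt n$ and $(y^*)^2\le C(X_k+y^2)$. Lemma~\ref{lem:cramer} now gives the claim.
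\end{proof}

\subsection{Proof of Theorem~\ref{thm:poisson}}

After rescaling $T$, we may assume that $m=1$. Call a quantity \emph{negligible} if it is $O(e^{-c\log^2n})$; such errors stay negligible after summation over $n^p$ terms. Put $Y_k=\sqrt N(\Gamma_k-1)$ and $L=\lceil\sqrt n\log n\rceil$.

\emph{Step 1: truncation.} By \eqref{eq:tail}, the probability that some eigenvalue satisfies $\sqrt N(|\lambda_i|^2-1)>\log n$ is negligible. So is the contribution of that region to \eqref{eq:beta}. We may therefore remove the region from $\Omega_n$.

The events $\{X_k>\log n\}$ have negligible probability. If $X_L\le\log n$, then $\tr S_L/(n-L)\le1-c\log n/\sqrt n$. By \eqref{eq:conc} and \eqref{eq:mono}, $\P[Y_k\ge0]$ is negligible for every $k>L$.

\emph{Step 2: conditional densities.} Let $1\le k\le L$ and assume $X_{k-1}\le\log n$. We have $q_n(k/n)=1-k/N+O(k^2/n^2)$ and $N(k/n)=N(1+O(k/n))$. So Theorem~\ref{thm:profile} gives, uniformly for $-1\le y\le1+\log n$,
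\begin{equation}\label{eq:logtail}
\log\P[Y_k>y\mid\F_{k-1}]=\log\Phi\bigl(y+k/\sqrt N\bigr)+O(n^{-1/2}\log^3n).
\end{equation}
The conditional law of $Y_k$ is an affine image of the uniform law on a simplex. It is therefore log-concave, and the left side of \eqref{eq:logtail} is concave in $y$. Its derivative lies between the left and right difference quotients of step $n^{-1/4}$. Since $(\log\Phi)''$ is bounded, this derivative equals $(\log\Phi)'(y+k/\sqrt N)+O(n^{-1/4}\log^3n)$.

As $-(\log\Phi)'\ge c$ on $[0,\infty)$, the conditional density of $Y_k$ is $(1+o(1))\varphi(y+k/\sqrt N)$, uniformly for $0\le y\le\log n$. Now fix $p$. Take distinct $k_1,\dots,k_p\le L$ and Borel functions $0\le\psi_j\le1$ supported in $[0,\log n]$. Conditioning successively, starting from the largest index, we obtain uniformly
\begin{equation}\label{eq:product}
\E\prod_{j=1}^p\psi_j(Y_{k_j})=(1+o(1))\prod_{j=1}^p\int\psi_j(y)\varphi\bigl(y+k_j/\sqrt N\bigr)\,dy+\text{negligible}.
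\end{equation}

\emph{Step 3: factorial moments.} Let $f$ be the indicator of $\Omega_n$, and define an $L\times L$ matrix by
\[
K(k,l)=\int_{y_n}^\infty\bigl|\hat f_{k-l}(1+y/\sqrt N)\bigr|\,\varphi\bigl(y+k/\sqrt N\bigr)\,dy .
\]
A Riemann sum shows that $\sum_{k\le L}\varphi(y+k/\sqrt N)=(1+o(1))\sqrt N\,\Phi(y)$, uniformly for $0\le y\le\log n$. In polar coordinates, \eqref{eq:beta} thus says that $\tr K\to\beta$. Parseval's identity gives $\sum_l|\hat f_l|^2=\hat f_0$. By the Cauchy--Schwarz inequality,
\[
\|K\|_{\mathrm{HS}}^2\le\Phi(y_n)\tr K\to0 .
\]

Insert Step 1 and \eqref{eq:product} into \eqref{eq:factorial}. The main term becomes $(1+o(1))\sum^*\prod_jK(k_j,k_j)+o(1)$. This tends to $\beta^p$, because $\max_kK(k,k)\le\Phi(y_n)\to0$. The term indexed by $\pi\ne\mathrm{id}$ is at most $(1+o(1))\prod\tr K^\ell+o(1)$, where $\ell$ runs over the cycle lengths of $\pi$. It tends to $0$, since $\tr K^\ell\le\|K\|_{\mathrm{HS}}^\ell$ for $\ell\ge2$. The factorial moments of the count therefore converge to $\beta^p$ for every $p$, which proves the theorem. \qed

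\subsection{Proof of Theorem~\ref{thm:ring}}

We first show that for each $x\in(0,1)$, with $k=\lceil xn\rceil$,
\begin{equation}\label{eq:lln}
\Gamma_k\to q(x)\quad\text{in probability.}
\end{equation}

Suppose that $x<x_\mu$. Construct $v_1,\dots,v_k$ by orthonormalizing the columns of an $n\times k$ standard complex Gaussian matrix $G$, with rows $g_i^*$. Let $W=G^*MG=\sum_ia_ig_ig_i^*$. The squared distance from the last column of $G$ to the span of the others is a gamma variable $\chi$ of shape $n-k+1$. The corresponding squared distance for $TG$ is $1/(W^{-1})_{kk}$. Hence
\begin{equation}\label{eq:wishart}
\chi\,\Gamma_k=1/(W^{-1})_{kk}.
\end{equation}

For some $\delta>0$, more than $k+\delta n+1$ of the $a_i$ exceed $\delta$. A $(k+\lfloor\delta n\rfloor)\times k$ Gaussian matrix has least singular value at least $c\sqrt n$, except with probability $e^{-cn}$ \cite[Section 7]{HT}. So with probability tending to $1$, we have $W_i:=W-a_ig_ig_i^*\ge cn$ for all $i$.

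Let $\omega=\tr W^{-1}$ and $\xi_i=\ip{g_i}{W_i^{-1}g_i}$. Interlacing gives $|\tr W_i^{-1}-\omega|\le\|W_i^{-1}\|\le C/n$. Since $g_i$ is independent of $W_i$, the Hanson--Wright inequality \cite{V} shows that $\max_i|\xi_i-\omega|\le n^{-1/4}$ with probability tending to $1$. By the Sherman--Morrison formula,
\[
k=\sum_ia_i\ip{g_i}{W^{-1}g_i}=\sum_i\frac{a_i\xi_i}{1+a_i\xi_i}.
\]
Thus $h_n((\omega-n^{-1/4})_+)\le k/n\le h_n(\omega+n^{-1/4})$. As $h_n\to h$ pointwise and $h$ is strictly increasing, $\omega\to u=h^{-1}(x)$ in probability.

The law of $W$ is invariant under unitary conjugation, so \eqref{eq:conc} gives $k(W^{-1})_{kk}\to u$ in probability. By \eqref{eq:wishart}, $\Gamma_k\to x/(u(1-x))=q(x)$.

If $0<x_\mu\le x<1$, then \eqref{eq:lln} follows from \eqref{eq:mono}, because $q(x')\to0$ as $x'\uparrow x_\mu$. If $\mu=\delta_0$, note that $\Gamma_k$ can only increase when $M$ is replaced by $M+\varepsilon$, and that the limit is then $\varepsilon$. This proves \eqref{eq:lln} in all cases.

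Now let $f\colon\C\to\R$ be continuous with compact support. By \eqref{eq:lln} and dominated convergence in $x$,
\[
\frac1n\sum_k\hat f_0(\Gamma_k)\to\int_0^1\hat f_0(q(x))\,dx=\int f\,d\nu_\mu\qquad\text{in }L^1 .
\]
By Lemma~\ref{lem:kostlan}, the same holds for $\frac1n\sum_i\hat f_0(|\lambda_i|^2)$. For the remainder $f^\perp(w)=f(w)-\hat f_0(|w|^2)$, the bound \eqref{eq:factorial} with $p=2$ and Parseval's identity give
\[
\E\Bigl(\sum_if^\perp(\lambda_i)\Bigr)^2\le n\|f^\perp\|_\infty^2+\sum_{k\ne l}\E\bigl|\hat f_{k-l}(\Gamma_k)\bigr|^2\le2n\|f^\perp\|_\infty^2 .
\]
Hence $\frac1n\sum_if(\lambda_i)\to\int f\,d\nu_\mu$ in probability. Since $\nu_\mu$ is a probability measure, the theorem follows. \qed

\section{Proofs of the results in Sections~\ref{sec:intro} and \ref{sec:applications}}

\begin{proof}[Proof of Theorem~\ref{thm:gumbel}]
Fix $x\in\R$. Let $b=1+\sqrt{\gamma/4N}+x/\sqrt{4N\gamma}$ and
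\[
y=\sqrt N(b^2-1)=\sqrt\gamma+x/\sqrt\gamma+O(n^{-1/2}\log n).
\]
For $\Omega_n=\{|w|>b\}$, the left side of \eqref{eq:beta} is
\[
\sqrt N\int_0^\infty\Phi(y+s)\,ds\sim\frac{\sqrt N\varphi(y)}{y^2}\to e^{-x}.
\]
Next define $b$ and $y$ with $\gamma'$ in place of $\gamma$, and let $\Omega_n=\{\operatorname{Re}w>b\}$. The circle $|w|^2=b^2+s/\sqrt N$ meets $\Omega_n$ in an arc of angle $2\arctan(\sqrt s\,N^{-1/4}/b)$. So the left side of \eqref{eq:beta} is asymptotic to
\[
\frac{N^{1/4}}\pi\int_0^\infty\Phi(y+s)\sqrt s\,ds\sim\frac{N^{1/4}\varphi(y)}{2\sqrt\pi\,y^{5/2}}\to e^{-x}.
\]
In both cases, Theorem~\ref{thm:poisson} shows that $\Omega_n$ contains no eigenvalue of $A/\sqrt m$ with probability tending to $\exp(-e^{-x})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:jlm}]
Theorem~\ref{thm:mgf} with $z=t(\pi/N_r)^{1/4}$, together with \eqref{eq:Lasym}, shows that the moment generating function of $(\pi/N_r)^{1/4}\Xi_r$ converges to $e^{t^2/2}$. This gives the first claim.

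In the three deviation regimes, take the speed $\kappa$ to be $\Delta^2/\sqrt{N_r}$, $\sqrt{N_r}$ and $\Delta^3/N_r$ respectively. For fixed $t\ne0$, Theorem~\ref{thm:mgf} applies to $z=t\kappa/\Delta$. It shows that $\kappa^{-1}\log\E e^{t\kappa\Xi_r/\Delta}$ converges to
\[
\frac{t^2}{2\sqrt\pi},\qquad\Lambda(t/s),\qquad\frac{2\sqrt2}3|t|^{3/2}
\]
respectively. These functions are finite and differentiable on $\R$. Their convex conjugates are continuous, and at $\pm1$ they equal $\sqrt\pi/2$, $I(s)$ and $1/6$. The G\"artner--Ellis theorem \cite{DZ} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:random}]
Every subsequence has a further subsequence along which Assumptions~\ref{ass} hold almost surely. Apply Theorem~\ref{thm:gumbel} conditionally on $T$ and use dominated convergence. Under the additional conditions, replacing $m,N$ by $\bar m,\bar N$ moves the centring by $o((n\log n)^{-1/2})$ and multiplies the scale by $1+o(1)$, in probability.
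\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sum}]
The law of $A$ is invariant on both sides, $\|A\|\le d$, and $\mu_n$ converges by asymptotic freeness. Each $U_i$ may be multiplied by an independent phase without changing its law. It follows that $\frac1n\E\tr AA^*=d$ and $\frac1n\E\tr(AA^*)^2=2d^2-d$. Both normalized traces are $O(n^{-1/2})$-Lipschitz on $\mathrm U(n)^d$ for the Hilbert--Schmidt metric. By concentration on the unitary group \cite{M}, they differ from their means by $O(1/n)$ in probability. Thus $m=d+O(1/n)$ and $\sigma^2=d(d-1)+O(1/n)$ in probability, and Proposition~\ref{prop:random} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:mgf}}

Write $k_r=nx_r$. Fix a small $\delta>0$, let $k_+=\lfloor k_r+\delta n\rfloor$, and apply Theorem~\ref{thm:profile} with some $x^*\in(\lim x_r+\delta,x_\mu)$. Put $X=\max_{k\le k_+}X_k$. A union bound gives $\P[X>t]\le Cne^{-ct^2}$, and hence
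\begin{equation}\label{eq:X}
\log\E e^{aX}\le C\bigl(a\sqrt{\log n}+a^2\bigr),\qquad a\ge0 .
\end{equation}
By Lemma~\ref{lem:kostlan}, $-\Xi_r$ has the law of $\Xi'+J$, where
\[
\Xi'=\sum_{k=1}^{k_+}\mathbf 1_{\Gamma_k>r^2}-k_r,\qquad J=\sum_{k>k_+}\mathbf 1_{\Gamma_k>r^2}.
\]
Since $\Lambda$ is even, it suffices to prove the theorem for $\Xi'+J$.

For $0\le k<k_+$, define $s_k\in[-\infty,\infty]$ by $\Phi(s_k)=\P[\Gamma_{k+1}>r^2\mid\F_k]$. Let $\mathcal L(z)=\sum_{k<k_+}g_z(s_k)-zk_r$. Successive conditioning gives
\begin{equation}\label{eq:mart}
\E\exp\bigl(z\Xi'-\mathcal L(z)\bigr)=1,\qquad z\in\R .
\end{equation}
In the independent setting of \cite{FL}, $\mathcal L$ is the cumulant generating function itself. Here it is random, but close to the same integral.

\begin{lemma}\label{lem:L}
Almost surely, $|\mathcal L(z)-\sqrt{N_r}\Lambda(z)|\le C(|z|X+z^2)$ for all $z\in\R$.
\end{lemma}
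\begin{proof}
We claim that for all $s\in\R$,
\begin{equation}\label{eq:count}
\#\{k<k_+:s_k<s\}=k_r+s\sqrt{N_r}+O(X+s^2).
\end{equation}
This is trivial if $X>c_1n$ or $|s|>c_1\sqrt n$, for any fixed $c_1>0$. So assume the opposite, with $c_1$ small depending on $\delta$. Put $y_k=(k-k_r)/\sqrt{N_r}$. With $y_k$ in place of $s_k$, \eqref{eq:count} holds with error $O(1)$. It remains to count the indices $k$ for which exactly one of $s_k<s$ and $y_k<s$ holds.

If $k<k_r-\delta n$, then $\tr S_k/(n-k)\ge r^2+c$ by Theorem~\ref{thm:profile}(i). So \eqref{eq:conc} gives $s_k\le-c\sqrt n$, and both inequalities hold.

If $|k-k_r|\le\delta n$, a Taylor expansion gives $\sqrt{N(k/n)}\,(r^2/q_n(k/n)-1)=y_k+O(y_k^2/\sqrt n)$. By Theorem~\ref{thm:profile}(ii),
\[
|s_k-y_k|\le C\,\frac{X+y_k^2}{\sqrt n}\le\frac{CX}{\sqrt n}+\frac{|y_k|}2,
\]
where the last step uses that $\delta$ is small. If exactly one of the two inequalities holds, then $|y_k-s|\le|s_k-y_k|$. This implies first $|y_k|\le2|s|+2CX/\sqrt n$, and then $|y_k-s|\le C(X+s^2)/\sqrt n$. There are $O(X+s^2)$ such indices, which proves \eqref{eq:count}.

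For $z\ne0$, the function $g_z/z$ decreases from $1$ to $0$. It is thus the tail function of a probability measure $\rho_z$ on $\R$, and \eqref{eq:Lambda} reads $\Lambda(z)=z\int s\,d\rho_z(s)$. The bound $g_z(s)/z\le e^{|z|}\Phi(s)$ and the identity $g_z(s)=z+g_{-z}(-s)$ give $\rho_z(\{|s|>t\})\le2e^{|z|}\Phi(t)$. Hence $\int s^2d\rho_z\le C(1+|z|)$. Integrating \eqref{eq:count} against $\rho_z$ and multiplying by $z$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:J}
If $0\le a=o(n)$, then $\E e^{aJ}\le1+e^{-cn}$.
\end{lemma}
\begin{proof}
Let $S=S_{k_+}$. On the event $\{X\le c_1n\}\in\F_{k_+}$, we have $\tr S/(n-k_+)\le r^2-2c_2$ for some $c_2>0$. By \eqref{eq:mono} and exchangeability,
\[
\P[J\ge j\mid\F_{k_+}]\le n^j\,\P\bigl[\ip{v_{k_++i}}{Sv_{k_++i}}>r^2\text{ for all }i\le j\bigm|\F_{k_+}\bigr].
\]
For $i\le c_3n$ with $c_3$ small, the compression of $S$ to $H_{k_++i-1}$ has normalized trace at most $r^2-c_2$. Applying \eqref{eq:conc} successively bounds the last probability by $(2e^{-cn})^{\min(j,\lfloor c_3n\rfloor)}$. This is at most $e^{-c'nj}$, because $j\le n$. The event $\{X>c_1n\}$ contributes at most $e^{an}\P[X>c_1n]\le e^{-cn^2}$ to the expectation. Summing over $j$ concludes the proof.
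\end{proof}

We can now finish the proof. Fix $p>1$ and let $p'=p/(p-1)$. H\"older's inequality and \eqref{eq:mart}, used at $pz$ and at $z/p$, give
\[
\Bigl(\E e^{-p'(\mathcal L(z/p)+zJ/p)}\Bigr)^{-p/p'}\le\E e^{z(\Xi'+J)}\le\Bigl(\E e^{p'(\mathcal L(pz)/p+zJ)}\Bigr)^{1/p'} .
\]
Separate $J$ from $\mathcal L$ by the Cauchy--Schwarz inequality, and apply Lemmas~\ref{lem:L} and \ref{lem:J} and the bound \eqref{eq:X}. We obtain
\[
p\sqrt{N_r}\,\Lambda(z/p)-\mathcal E\le\log\E e^{z(\Xi'+J)}\le p^{-1}\sqrt{N_r}\,\Lambda(pz)+\mathcal E,\qquad
\mathcal E=C_p\bigl(|z|\sqrt{\log n}+z^2+e^{-cn}\bigr).
\]
By \eqref{eq:Lasym}, $\sqrt{N_r}\Lambda(z)\asymp\sqrt n\min(z^2,|z|^{3/2})$. Hence $\mathcal E=o(\sqrt{N_r}\Lambda(z))$ in the stated range of $z$. The same asymptotics show that $\Lambda(pz)/\Lambda(z)\to1$ as $p\to1$, uniformly in $z\ne0$. Letting $n\to\infty$ and then $p\downarrow1$ proves the theorem. \qed

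\appendix
\section{Proof of Lemma~\ref{lem:kostlan}}\label{sec:app}

For any matrix $A$, let $R_k$ be the distance from its $k$-th column to the span of the preceding ones. For $A=UTV$ we have $R_k^2=\Gamma_k$.

Suppose first that $A$ has a density $F$ on $\C^{n\times n}$ which is invariant under left and right unitary multiplication. Put
\[
\mathcal H(w)=\int F(\diag(w)+\Theta)\,d\Theta,\qquad w\in\C^n,
\]
where $\Theta$ runs over the strictly upper triangular matrices. Invariance under diagonal unitary matrices shows that $\mathcal H$ depends only on $r=(|w_1|,\dots,|w_n|)$.

By the Jacobian of the Schur decomposition \cite[Chapter 6]{HKPV}, the eigenvalues listed in uniformly random order have density proportional to $\prod_{i<j}|w_i-w_j|^2\,\mathcal H(w)$. In particular, $\mathcal H$ is symmetric almost everywhere. By the Jacobian of the QR decomposition, $(R_1,\dots,R_n)$ has density proportional to $\mathcal H(r)\prod_kr_k^{2(n-k)+1}$.

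For a permutation $\alpha$ of $\{1,\dots,n\}$, set $D_\alpha(r)=\prod_ir_i^{2(n-\alpha(i))}$. Normalize $d\varrho=\mathcal H(r)\prod_ir_i\,dr_i$ so that $D_{\mathrm{id}}\,d\varrho$ is a probability measure. By symmetry, $D_\alpha\,d\varrho$ is then the law of $(R_{\alpha(1)},\dots,R_{\alpha(n)})$. Expanding the Vandermonde determinant, the law of the eigenvalues $r_je^{i\theta_j}$ is
\[
\frac1{n!}\sum_{\alpha,\alpha'}\operatorname{sgn}(\alpha\alpha')\sqrt{D_\alpha D_{\alpha'}}\;d\varrho\,\prod_{j=1}^ne^{i(\alpha'(j)-\alpha(j))\theta_j}\frac{d\theta_j}{2\pi}.
\]
Integration over all the angles leaves only the terms $\alpha=\alpha'$. This proves the first assertion.

Next, integrate $\prod_{j\le p}f(r_je^{i\theta_j})$ and multiply by $n!/(n-p)!$. Only pairs with $\alpha(j)=\alpha'(j)$ for all $j>p$ contribute. For such a pair, write $\alpha(j)=k_j$ and $\alpha'(j)=k_{\pi(j)}$ for $j\le p$. Each choice of $k_1,\dots,k_p$ and $\pi$ arises from $(n-p)!$ pairs, and the terms with $\pi=\mathrm{id}$ give the main term of \eqref{eq:factorial}.

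In the other terms, take absolute values and use $\sqrt{D_\alpha D_{\alpha'}}\le(D_\alpha+D_{\alpha'})/2$. Since $|\hat f_l|=|\hat f_{-l}|$, exchanging $\alpha$ and $\alpha'$ shows that the two halves have the same sum. This proves \eqref{eq:factorial} when $A$ has a density.

For $A=UTV$, apply the above to $A+\varepsilon G$, where $G$ is an independent Ginibre matrix, and let $\varepsilon\to0$. The eigenvalues converge as a multiset. If $T$ has rank $\ell$, the first $\ell$ columns of $A$ are almost surely linearly independent, so $R_k$ converges for $k\le\ell$. For $k>\ell$, $R_k$ is at most the distance from the $k$-th column to the span of the first $\ell$ columns, and this distance tends to $0$. We obtain the first assertion, and \eqref{eq:factorial} for bounded continuous $f$.

Finally, by rotation invariance and the first assertion, the mean eigenvalue measure is $\sum_k\operatorname{Law}(R_ke^{i\theta})$ with $\theta$ uniform and independent. A bounded Borel function is an almost everywhere limit, for this measure, of uniformly bounded continuous functions. Dominated convergence extends \eqref{eq:factorial} to it. \qed

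\end{document}
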